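\documentclass{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qtn}{Question}

\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\Gam}{\Gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\conj}{\overline}

\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\alb}{alb}
\DeclareMathOperator{\tr}{tr}

\title{Yang's problem for sectional curvature and complex submanifolds of Euclidean space with almost optimal pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

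\begin{document}

\maketitle

\begin{abstract}
Yang asked whether a complete complex submanifold of $\bbC^N$ can have holomorphic sectional curvature bounded away from zero, and whether it can be bounded. We show that in every dimension it can do both at once, and with Riemannian sectional curvature in place of holomorphic sectional curvature. The pointwise pinching of our examples is arbitrarily close to $\frac14$, a value that cannot be attained. We also construct proper holomorphic embeddings of complex hyperbolic space into $\bbC^N$ that distort the metric by an arbitrarily small amount, and compact complex manifolds immersed in abelian varieties with negative sectional curvature. All the examples are built from Hecke translates of one holomorphic $1$-form on an arithmetic ball quotient.
\end{abstract}

\section{Introduction}\label{sec:Intro}

Let $Y$ be an $n$-dimensional complex submanifold of $\bbC^N$ that is complete in the induced metric. By the Gauss equation, its holomorphic sectional and bisectional curvatures are nonpositive. In 1977, Yang \cite{Yang} asked whether the holomorphic sectional curvature of $Y$ can be bounded above by a negative constant, and whether $Y$ can be a bounded subset of $\bbC^N$. He proved that the first is impossible for hypersurfaces.

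Each question is now known to have a positive answer. Complete bounded curves were constructed by Jones \cite{Jones}, and complete bounded submanifolds of higher dimension by Alarc\'on--Forstneri\v c \cite{AF}, Globevnik \cite{Globevnik}, and Drinovec Drnov\v sek \cite{DD}. Mohsen \cite{Mohsen} produced complete intersections with negative bisectional curvature in projective manifolds. Inside an abelian variety, these lift to periodic submanifolds of $\bbC^N$ that answer the first question.

None of these constructions controls the Riemannian sectional curvature when $n \ge 2$. The difficulty is of a different kind. Negative bisectional curvature is a nondegeneracy condition on the second fundamental form, so it can be obtained by transversality, whereas the sectional curvature of a complex submanifold has no preferred sign. For instance, a complete intersection of dimension at least two in an abelian variety has free abelian fundamental group, so by Preissman's theorem it carries no negatively curved metric at all. For $n \ge 2$ we know of no earlier example of a complete complex submanifold of $\bbC^N$, bounded or not, with sectional curvature bounded above by a negative constant. Our first result answers both of Yang's questions, in this stronger form, with a single submanifold. Let $\bbB^n$ denote the unit ball of $\bbC^n$.

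\begin{thm}\label{thm:Bounded}
For every $n \ge 2$ and $\ep > 0$ there is a holomorphic embedding $\Phi : \bbB^n \to \bbC^N$, for some $N$, such that:
\begin{enumerate}
\item the image of $\Phi$ is bounded;
\item the induced metric is complete;
\item all sectional curvatures of the induced metric are at most $-1$;
\item the ratio of any two sectional curvatures at the same point is less than $4 + \ep$.
\end{enumerate}
\end{thm}

Nadirashvili \cite{Nadirashvili} settled conjectures of Hadamard and Calabi--Yau by constructing a complete bounded minimal surface of negative curvature in $\bbR^3$. Complex submanifolds are minimal, so we obtain the following analogue in high codimension.

\begin{cor}\label{cor:Hadamard}
In every even dimension $2n \ge 4$ there is a complete, bounded, embedded minimal submanifold of a Euclidean space with sectional curvature at most $-1$.
\end{cor}

The curvature in Theorem \ref{thm:Bounded} cannot be bounded from below, by Omori's maximum principle \cite{Omori}. If boundedness of the image is given up, then the pinching can be made uniform. Let $g$ be the complex hyperbolic metric on $\bbB^n$, scaled so that its sectional curvatures fill the interval $[-4, -1]$, and let $g_0$ be the Euclidean metric.

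\begin{thm}\label{thm:Proper}
For every $n \ge 2$ and $\ep > 0$ there is a proper holomorphic embedding $\Psi : \bbB^n \to \bbC^N$, for some $N$, such that
\[
(1 - \ep)\, g \le \Psi^* g_0 \le (1 + \ep)\, g
\]
and all sectional curvatures of $\Psi^* g_0$ lie in $(-4 - \ep, -1 + \ep)$.
\end{thm}

This should be compared with Calabi's theorem \cite{Calabi} that no open subset of $(\bbB^n, g)$ has a holomorphic isometric immersion into a finite-dimensional Euclidean space. Theorem \ref{thm:Proper} says that the obstruction disappears, on the whole ball, once any distortion is allowed. Calabi's theorem also implies that the constant $4$ in our results is optimal, and that $N$ must tend to infinity in Theorem \ref{thm:Proper} as $\ep \to 0$. See Proposition \ref{prop:Sharp}.

Both theorems are deduced from the following compact version. Lattices of simplest type exist for every $n$ and are defined in \S \ref{ssec:Arithmetic}.

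\begin{thm}\label{thm:Compact}
Let $\Gam \subset \PU(n, 1)$ be a cocompact arithmetic lattice of simplest type and let $0 < \ep < 1$. There exist a torsion-free subgroup $\Gam' \subset \Gam$ of finite index and a flat K\"ahler metric $h$ on the Albanese variety of $X' = \bbB^n / \Gam'$ such that the Albanese map satisfies
\[
(1 - \ep)\, g \le \alb^* h \le (1 + \ep)\, g
\]
and all sectional curvatures of $\alb^* h$ lie in $(-4 - \ep, -1 + \ep)$.
\end{thm}

The use of Hecke translates to put holomorphic forms in general position goes back to Clozel \cite{Clozel}; see also Venkataramana \cite{Venkataramana}. It was used by Eyssidieux \cite{Eyssidieux} and Llosa Isenrich--Py \cite{LIP} to show that the Albanese map of some finite covering is an immersion, which is the closest earlier result to Theorem \ref{thm:Compact}. What we add is control of the induced metric. For $n = 1$ such control follows from the theorem of Kazhdan and Rhodes on canonical metrics in towers of Riemann surfaces \cite{Rhodes}. That theorem rests on the square-integrable holomorphic $1$-forms of the disk, and $\bbB^n$ has no such forms when $n \ge 2$.

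Theorem \ref{thm:Compact} gives an almost isometric immersion $F : \bbB^n \to \bbC^q$. To pass from it to Theorem \ref{thm:Bounded}, we average dilations of $F$ to obtain bounded, almost conformal maps, each concentrated near a sphere. We then add infinitely many of these, turning each one so that it is almost orthogonal to the preceding sum. Lengths then add linearly, while the size of the image adds in squares. Orthogonal increments of this kind are familiar from the work of L\o w \cite{Low}, Forstneri\v c \cite{Forstneric}, and Nadirashvili \cite{Nadirashvili}.

The paper is laid out as follows. Background is collected in \S \ref{sec:Prelims}, and Theorem \ref{thm:Compact} is proved in \S \ref{sec:Hecke}. In \S \ref{sec:Blocks} we construct the building blocks and show how to add them. Theorems \ref{thm:Bounded} and \ref{thm:Proper} are proved in \S \ref{sec:Proofs}, and \S \ref{sec:Qns} discusses sharpness and what remains open.

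\section{Preliminaries}\label{sec:Prelims}

\subsection{The ball and its holomorphic maps}\label{ssec:Ball}

We write $|v|$ for the Euclidean norm of a vector and $|v|_z$ for its $g$-norm at $z \in \bbB^n$, so that
\begin{equation}\label{eq:Metric}
|v|_z^2 = \frac{|v|^2}{1 - |z|^2} + \frac{|\langle v, z \rangle|^2}{(1 - |z|^2)^2}.
\end{equation}
The group $\PU(n, 1)$ acts transitively by holomorphic isometries, and the stabilizer of a point acts irreducibly on the tangent space \cite{Goldman}. For a linear map $L$ from $T_z \bbB^n$ to a Euclidean space, $\|L\|_z$ is its operator norm with respect to $|\cdot|_z$.

Define the \emph{depth} of $z$ to be
\[
s(z) = -\log(1 - |z|) \in [0, \infty),
\]
and let $D(z)$ be the $g$-ball of radius $1$ about $z$. By \eqref{eq:Metric}, the function $s$ is $2$-Lipschitz for $g$, and
\begin{equation}\label{eq:Euclid}
|v| \le 2 e^{-s(z)/2}\, |v|_z.
\end{equation}
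Hence the Euclidean diameter of $D(z)$ is at most an absolute constant times $e^{-s(z)/2}$. Moving $z$ to the origin and applying Cauchy's inequality, we find that any vector-valued holomorphic map $u$ satisfies
\begin{equation}\label{eq:Cauchy}
\|du\|_z \le \sup_{\bbB^n} |u| \qquad \textrm{and} \qquad \|du\|_z \le 2 \sup_{D(z)} |u|.
\end{equation}

Because our maps are holomorphic, control of the first derivative already controls the curvature.

\begin{lem}\label{lem:Curvature}
For every $\ep > 0$ there is $\kappa = \kappa(n, \ep) \in (0, 1)$ with the following property. If $N$ is arbitrary and $f : D(z) \to \bbC^N$ is holomorphic with
\[
(1 - \kappa)\, g \le f^* g_0 \le (1 + \kappa)\, g,
\]
then all sectional curvatures of $f^* g_0$ at $z$ lie in $(-4 - \ep, -1 + \ep)$.
\end{lem}

\begin{proof}
We may assume $z = 0$. The coefficients of $f^* g_0$ are $\langle \partial_i f, \partial_j f \rangle$, and the hypothesis bounds $|\partial_i f|$ on $D(0)$. The constants in Cauchy's estimates do not depend on the dimension of the target. These coefficients are therefore bounded in $C^3$ on a fixed smaller ball by a constant depending only on $n$. If the lemma failed, there would be counterexamples $f_j$ with $\kappa_j \to 0$. By Arzel\`a--Ascoli, $f_j^* g_0$ would converge to $g$ in $C^2$ near the origin, and so would the curvature tensors. This is a contradiction.
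\end{proof}

We also need the following case of Krantz's estimates for the $\conj{\partial}$-equation \cite{Krantz}, which give the H\"older exponent $\frac12 - \frac{n+1}{p}$ for data in $L^p$ with $p > 2n + 2$. The norms here are the Euclidean ones.

\begin{thm}[Krantz]\label{thm:Krantz}
Let $p = 4(n + 1)$. There is a constant $C_n$ such that, for every smooth $\conj{\partial}$-closed $(0, 1)$-form $\phi$ on $\bbB^n$ with bounded coefficients, the equation $\conj{\partial} u = \phi$ has a solution with
\[
\|u\|_{C^{1/4}(\conj{\bbB^n})} \le C_n \|\phi\|_{L^p(\bbB^n)}.
\]
\end{thm}

\subsection{Arithmetic lattices}\label{ssec:Arithmetic}

Let $k \neq \bbQ$ be a totally real number field and $\ell / k$ a totally imaginary quadratic extension. Choose a hermitian form on $\ell^{n+1}$ that has signature $(n, 1)$ at one real place of $k$ and is definite at the others. Its integral unitary group projects to a cocompact lattice in $\PU(n, 1)$, and the lattices commensurable with one of these are the cocompact lattices \emph{of simplest type}.

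We use two facts about such a lattice $\Gam$. First, its commensurator
\[
\Comm(\Gam) = \{ \gamma \in \PU(n, 1) : \gamma^{-1} \Gam \gamma \ \textrm{is commensurable with}\ \Gam \}
\]
is dense in $\PU(n, 1)$, because it contains the image of the $k$-points of the unitary group. Second, by a theorem of Kazhdan \cite{Kazhdan} (see also \cite[Ch.\ VIII]{BW}), $\Gam$ has a torsion-free subgroup of finite index with positive first Betti number. By Hodge theory, the corresponding ball quotient carries a nonzero holomorphic $1$-form.

\section{The proof of Theorem \ref{thm:Compact}}\label{sec:Hecke}

Replace $\Gam$ by a subgroup of finite index, so that $X = \bbB^n / \Gam$ is a compact manifold with a nonzero holomorphic $1$-form. Let $\alpha$ be the lift of this form to $\bbB^n$, and write $|\alpha|^2$ for the semipositive hermitian form $v \mapsto |\alpha(v)|^2$.

We want to approximate $g$ by a sum of translates of $|\alpha|^2$ at \emph{every} point of the ball. For this we use sums that are $\Gam$-invariant, although their individual terms are not. The next proposition is a soft form of the equidistribution of Hecke points \cite{COU}, and we give a direct proof.

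\begin{prop}\label{prop:Average}
For every $\kappa > 0$ there are $\gamma_1, \dots, \gamma_r \in \Comm(\Gam)$ and $c_1, \dots, c_r > 0$ such that
\[
(1 - \kappa)\, g \le \sum_{j = 1}^r c_j\, |\gamma_j^* \alpha|^2 \le (1 + \kappa)\, g
\]
everywhere on $\bbB^n$.
\end{prop}

\begin{proof}
Call a continuous tensor on $\bbB^n$ \emph{periodic} if it is invariant under a subgroup of finite index in $\Gam$. A periodic function $u$ has a mean $m(u)$, its average over any compact quotient on which it is defined, and $m(u \circ \gamma) = m(u)$ for $\gamma \in \Comm(\Gam)$. On periodic hermitian forms, $\|\sigma\|^2 = m(|\sigma|_g^2)$ is therefore an inner product norm preserved by $\Comm(\Gam)$.

Let $\calC_0$ be the set of $\Gam$-invariant forms that are finite convex combinations of the forms $|\gamma^* \alpha|^2$ with $\gamma \in \Comm(\Gam)$. It is convex and contains $|\alpha|^2$. The tensor $|\alpha|^2$ and its covariant derivative are bounded on $\bbB^n$, and all elements of $\calC_0$ obey the same bounds. The uniform closure $\calC$ of $\calC_0$ is thus a compact convex set of continuous hermitian forms on $X$. It has a unique element $\sigma_0$ of least norm.

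Given $\gamma \in \Comm(\Gam)$, write $\Gam \gamma \Gam$ as a disjoint union of cosets $\Gam \delta_1, \dots, \Gam \delta_d$ with $\delta_1 = \gamma$. The Hecke operator
\[
T_\gamma \sigma = \frac{1}{d} \sum_{i = 1}^d \delta_i^* \sigma
\]
takes $\Gam$-invariant forms to $\Gam$-invariant forms. It preserves $\calC_0$, and hence $\calC$. Each $\delta_i^* \sigma_0$ has the same norm as $\sigma_0$, so $\|T_\gamma \sigma_0\| \le \|\sigma_0\|$, and minimality gives $T_\gamma \sigma_0 = \sigma_0$. By strict convexity of the norm, the forms $\delta_i^* \sigma_0$ are all equal. Thus $\gamma^* \sigma_0 = \sigma_0$.

Since $\Comm(\Gam)$ is dense and $\sigma_0$ is continuous, $\sigma_0$ is invariant under $\PU(n, 1)$. So $\sigma_0 = c\, g$ for a constant $c$. The mean $m(\tr_g \sigma)$ takes the same positive value for all $\sigma \in \calC$, so $c > 0$. Now choose an element of $\calC_0$ sufficiently close to $\sigma_0$ and divide it by $c$.
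\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Compact}]
Let $\kappa \le \ep$ be as in Lemma \ref{lem:Curvature}, and apply Proposition \ref{prop:Average} with $\kappa / 2$. The group
\[
\Gam' = \Gam \cap \bigcap_{j = 1}^r \gamma_j^{-1} \Gam \gamma_j
\]
has finite index in $\Gam$, and each $\gamma_j^* \alpha$ descends to $X' = \bbB^n / \Gam'$. Hence $\gamma_j^* \alpha = \alb^* \xi_j$ for a translation-invariant holomorphic $1$-form $\xi_j$ on $\Alb(X')$. Fix any flat K\"ahler metric $h_0$ on $\Alb(X')$. For $\delta > 0$,
\[
h = \sum_{j = 1}^r c_j |\xi_j|^2 + \delta h_0
\]
is a flat K\"ahler metric. As $X'$ is compact, $(1 - \kappa) g \le \alb^* h \le (1 + \kappa) g$ when $\delta$ is small. The curvature bounds follow by applying Lemma \ref{lem:Curvature} to the lift of $\alb$ to universal covers.
\end{proof}

\section{Dilations and orthogonal sums}\label{sec:Blocks}

Fix $0 < \eta \le \frac18$. Lifting the Albanese map of Theorem \ref{thm:Compact} to universal covers gives a holomorphic map $F : \bbB^n \to \bbC^q$ with $F(0) = 0$ and
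\begin{equation}\label{eq:F}
(1 - \eta)\, |v|_z \le |dF_z(v)| \le (1 + \eta)\, |v|_z
\end{equation}
for all $z$ and $v$. This is the only property of $F$ that we use. Let $\calA^q$ denote the space of continuous maps $\conj{\bbB^n} \to \bbC^q$ that are holomorphic on $\bbB^n$.

We first decompose $F$ by depth. For $t \ge 0$, set $r_t = 1 - e^{-t}$ and
\[
p_t(z) = \frac{\partial}{\partial t} F(r_t z) = e^{-t}\, dF_{r_t z}(z).
\]
Then $p_t \in \calA^q$ and
\begin{equation}\label{eq:Decomposition}
F = \int_0^\infty p_t \, dt
\end{equation}
locally uniformly on $\bbB^n$.

\begin{lem}\label{lem:Pieces}
For $z \in \bbB^n$ of depth $s$,
\[
|p_t(z)| \le 2 \min(1, e^{s - t}) \qquad \textrm{and} \qquad \|dp_t\|_z \le 30\, e^{-|s - t|/2}.
\]
Moreover, $|p_t| \ge \frac14$ on the unit sphere.
\end{lem}

\begin{proof}
By \eqref{eq:Metric}, $|z|_{rz} = |z| / (1 - r^2 |z|^2)$. Since $1 - r_t |z| \ge \max(e^{-t}, e^{-s})$, the first inequality follows from \eqref{eq:F}. On the unit sphere, $|z|_{r_t z} \ge \frac12 e^t$, which gives the last assertion.

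If $s \le t$, then $|p_t| \le 2 e^{s + 2 - t}$ on $D(z)$, so $\|dp_t\|_z \le 4 e^2 e^{s - t} \le 30\, e^{s - t}$ by \eqref{eq:Cauchy}.

Suppose $s \ge t$. Put $\rho = r_{t + 1}$ and define $P$ on $\bbB^n$ by
\[
P(w) = e^{-t}\, dF_{r_t w / \rho}(w / \rho),
\]
so that $p_t(z) = P(\rho z)$. The same computation as above gives
\[
|P| \le \frac{2 e^{-t}}{\rho - r_t} = \frac{2}{1 - e^{-1}} \le 4,
\]
so $\|dP\|_w \le 4$ for all $w$ by \eqref{eq:Cauchy}. From \eqref{eq:Metric},
\[
|\rho v|_{\rho z}^2 \le \frac{1 - |z|^2}{1 - \rho^2 |z|^2}\, |v|_z^2 \le 2 e^{t + 1 - s}\, |v|_z^2.
\]
Hence $\|dp_t\|_z \le 4 \sqrt{2e}\, e^{-(s - t)/2}$, which is enough.
\end{proof}

We now reassemble the pieces with a slowly varying weight. For $a \ge 0$, define
\[
f_a = \int_0^\infty e^{-\eta |t - a|}\, p_t \, dt.
\]
The essential point of the next lemma is that the error in the derivative is small \emph{relative to the weight}. Thus $f_a$ is almost conformal even where its derivative is tiny.

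\begin{lem}\label{lem:Block}
We have $f_a \in \calA^q$ and $|f_a| \le 4 / \eta$, and $f_a \to 0$ locally uniformly on $\bbB^n$ as $a \to \infty$. For $z$ of depth $s$,
\[
\big\| df_a - e^{-\eta |s - a|}\, dF \big\|_z \le 320\, \eta\, e^{-\eta |s - a|}.
\]
\end{lem}

\begin{proof}
Since $|p_t| \le 2$, the integral converges uniformly on the closed ball and is bounded by $4 / \eta$. The bound $|p_t(z)| \le 2 e^{s - t}$ and dominated convergence show that $f_a \to 0$ locally uniformly. By \eqref{eq:Decomposition}, at the point $z$ we have
\[
df_a - e^{-\eta |s - a|}\, dF = \int_0^\infty \big( e^{-\eta |t - a|} - e^{-\eta |s - a|} \big)\, dp_t \, dt.
\]
The factor in parentheses has absolute value at most $e^{-\eta |s - a|} (e^{\eta |t - s|} - 1)$. The claim now follows from Lemma \ref{lem:Pieces}, because
\[
30 \int_{-\infty}^\infty \big( e^{\eta |u|} - 1 \big) e^{-|u|/2}\, du = \frac{120\, \eta}{\frac12 - \eta} \le 320\, \eta. \qedhere
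\]
\end{proof}

It remains to explain how a block can be added orthogonally to a given map. The required rotation is not holomorphic, but it is nearly constant on the scale at which the block varies, and the defect can be removed by solving a $\conj{\partial}$-equation.

\begin{prop}\label{prop:Add}
Let $G \in \calA^{q + 1}$ have no zero on $\conj{\bbB^n}$, and let $\tau > 0$. Let $(b_a)_{a \ge 0}$ be a uniformly bounded family in $\calA^q$ that tends to $0$ locally uniformly on $\bbB^n$ as $a \to \infty$. Then there are linear isometries $U(z) : \bbC^q \to \bbC^{q + 1}$, for $z \in \conj{\bbB^n}$, with the following property. For every sufficiently large $a$ there is $H \in \calA^{q + 1}$ with $|H(0)| \le \tau$ such that
\begin{align}
\big|\, |G + H|^2 - |G|^2 - |b_a|^2 \,\big| &\le \tau && \textrm{on}\ \conj{\bbB^n}, \label{eq:Pythagoras} \\
\| dH - U(z)\, db_a \|_z &\le \tau\, e^{-s(z)/8} && \textrm{for all}\ z \in \bbB^n. \label{eq:Derivative}
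\end{align}
\end{prop}

\begin{proof}
Let $M > 0$ be a bound for all the $|b_a|$. The spaces $G(z)^\perp$ form a continuous hermitian vector bundle of rank $q$ over the closed ball. This bundle is trivial, so it has a continuous orthonormal frame. Approximate the frame by smooth maps and apply the Gram--Schmidt process. This gives a smooth family of isometries $U(z)$ with $|U^* G| \le \tau / (4M)$ on $\conj{\bbB^n}$. In the rest of the proof, $C$ denotes constants independent of $a$ and $z$.

The form $\conj{\partial}(U b_a) = (\conj{\partial} U) b_a$ is $\conj{\partial}$-closed and has bounded coefficients. By dominated convergence it tends to $0$ in $L^p$ for every finite $p$. Theorem \ref{thm:Krantz} provides $u_a$ with
\[
\conj{\partial} u_a = \conj{\partial}(U b_a), \qquad \|u_a\|_{C^{1/4}} \to 0.
\]
Set $H = U b_a - u_a \in \calA^{q + 1}$. Then $H(0) \to 0$ as $a \to \infty$. Also
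\[
|G + U b_a|^2 - |G|^2 - |b_a|^2 = 2\, \mathrm{Re}\, \langle U^* G, b_a \rangle
\]
has absolute value at most $\tau / 2$. Since $u_a \to 0$ uniformly, \eqref{eq:Pythagoras} holds for large $a$.

Now fix $z$, of depth $s$, and consider the holomorphic map
\[
w \mapsto H(w) - U(z) b_a(w) + u_a(z) = \big( U(w) - U(z) \big) b_a(w) - \big( u_a(w) - u_a(z) \big).
\]
The Euclidean diameter of $D(z)$ is at most $C e^{-s/2}$. Bounding the right side on $D(z)$ and using \eqref{eq:Cauchy}, we get
\[
e^{s/8}\, \| dH - U(z)\, db_a \|_z \le C e^{-3s/8} \sup_{D(z)} |b_a| + C \|u_a\|_{C^{1/4}}.
\]
The first term on the right is small for large $s$, uniformly in $a$. For $s$ in a bounded range it tends to $0$ uniformly as $a \to \infty$. So the right side tends to $0$ uniformly in $z$, which proves \eqref{eq:Derivative}.
\end{proof}

\section{The proofs of Theorems \ref{thm:Bounded} and \ref{thm:Proper}}\label{sec:Proofs}

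We keep $\eta$ and $F$ as in \S \ref{sec:Blocks}. In this section $C$ denotes absolute constants. In particular they do not depend on $\eta$ or $q$, and we will choose $\eta$ at the end of each proof.

\subsubsection*{The bounded embedding}

We choose numbers $0 = a_0 < a_1 < a_2 < \cdots$ and maps $H_j \in \calA^{q + 1}$, $j \ge 1$, by induction. The terms with $j$ odd and those with $j$ even will be summed separately. Let $G_{-1} = G_0$ be a constant unit vector in $\bbC^{q + 1}$.

At step $j \ge 1$, apply Proposition \ref{prop:Add} to
\[
G = G_{j - 2}, \qquad b_a = \frac{1}{j} f_a, \qquad \tau = \tau_j = 2^{-j-1} \eta.
\]
The family $(b_a)$ qualifies by Lemma \ref{lem:Block}. Let $U_j$ be the resulting family of isometries. Choose $a_j \ge a_{j - 1} + 1$ large enough for the proposition, and so large that
\begin{equation}\label{eq:Gap}
e^{-\eta (a_j - a_{j - 1})} \le \frac{\eta}{8}.
\end{equation}
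Let $H_j$ be the map that the proposition provides for $a = a_j$, and put $G_j = G_{j - 2} + H_j$. By \eqref{eq:Pythagoras} and Lemma \ref{lem:Block},
\begin{equation}\label{eq:Size}
\frac12 \le |G_j|^2 \le 2 + \frac{16}{\eta^2} \sum_{i \ge 1} \frac{1}{i^2}
\end{equation}
on the closed ball. In particular $G_j$ has no zero, so the induction continues.

Define weights
\[
\chi_0(s) = e^{-\eta s}, \qquad \chi_j(s) = \frac{1}{j}\, e^{-\eta |s - a_j|} \quad (j \ge 1), \qquad W = \Big( \sum_{j \ge 0} \chi_j^2 \Big)^{1/2}.
\]
Then
\begin{equation}\label{eq:W}
e^{-s/8} \le W(s) \le \sqrt{3} \qquad \textrm{and} \qquad W(s') \le e^{\eta |s - s'|}\, W(s).
\end{equation}
Set $H_0 = f_0$, $U_0 = \mathrm{id}$ and $\tau_0 = 0$. Lemma \ref{lem:Block} and \eqref{eq:Derivative} give, for every $j \ge 0$ and every $z$ of depth $s$,
\begin{equation}\label{eq:Hj}
\| dH_j - \chi_j(s)\, U_j(z)\, dF \|_z \le 320\, \eta\, \chi_j(s) + \tau_j\, W(s).
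\end{equation}
The series $\sum \chi_j$ converges locally uniformly, and $|H_j(0)| \le \tau_j$ for $j \ge 1$. Hence the limits
\[
G_{\mathrm{odd}} = \lim_{i \to \infty} G_{2i + 1}, \qquad G_{\mathrm{even}} = \lim_{i \to \infty} G_{2i}
\]
exist locally uniformly on $\bbB^n$. Define
\[
\Phi(z) = \big( \eta z,\ H_0(z),\ G_{\mathrm{odd}}(z),\ G_{\mathrm{even}}(z) \big) \in \bbC^n \times \bbC^q \times \bbC^{q + 1} \times \bbC^{q + 1}.
\]

\begin{lem}\label{lem:Conformal}
For every $z \in \bbB^n$ of depth $s$ and every tangent vector $v$ at $z$,
\[
\big|\, |d\Phi_z(v)| - W(s)\, |v|_z \,\big| \le C \eta\, W(s)\, |v|_z.
\]
\end{lem}

\begin{proof}
Choose $m \ge 0$ with $a_m \le s \le a_{m + 1}$, and evaluate all weights at $s$. By \eqref{eq:Gap}, we have $\chi_{j - 1} \le \frac{\eta}{4} \chi_j$ for $1 \le j \le m$, and $\chi_{j + 1} \le \frac{\eta}{8} \chi_j$ for $j \ge m + 1$. Summing the two geometric series gives
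\begin{equation}\label{eq:Two}
\sum_{j \neq m, m + 1} \chi_j \le \eta W.
\end{equation}
So only two blocks matter at $z$, and they lie in different factors of the target.

Let $L$ be the linear map whose components in these two factors are $\chi_m U_m(z)\, dF_z$ and $\chi_{m + 1} U_{m + 1}(z)\, dF_z$, and whose other components are zero. Then
\[
|L(v)| = (\chi_m^2 + \chi_{m + 1}^2)^{1/2}\, |dF_z(v)|.
\]
By \eqref{eq:F} and \eqref{eq:Two}, this lies between $(1 - \eta)^2 W |v|_z$ and $(1 + \eta) W |v|_z$.

The difference $d\Phi_z - L$ has three kinds of terms. The differential of $\eta z$ has norm at most $2 \eta e^{-s/2} \le 2 \eta W$, by \eqref{eq:Euclid} and \eqref{eq:W}. The terms $\chi_j U_j(z)\, dF_z$ with $j \neq m, m + 1$ have total norm at most $2 \eta W$, by \eqref{eq:Two}. Finally, $\sum \chi_j \le 3 W$ and $\sum \tau_j \le \eta$, so the errors in \eqref{eq:Hj} have total norm at most $C \eta W$. Thus $\|d\Phi - L\|_z \le C \eta W$, and the lemma follows.
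\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Bounded}]
Up to scaling its first component, $\Phi$ is the graph of a holomorphic map, so it is an embedding. It is bounded by \eqref{eq:Size} and Lemma \ref{lem:Block}.

For small $\eta$, Lemma \ref{lem:Conformal} gives $|d\Phi_z(v)| \ge \frac12 W(s(z))\, |v|_z$. Recall that the depth is $2$-Lipschitz for $g$. A path that starts at the origin and leaves every compact set therefore has induced length at least
\[
\frac14 \int_0^\infty W(s)\, ds \ \ge\ \frac14 \sum_{j \ge 1} \int_{a_j}^{a_j + 1} \chi_j(s)\, ds \ \ge\ \frac{e^{-\eta}}{4} \sum_{j \ge 1} \frac{1}{j} \ =\ \infty.
\]
So the induced metric is complete.

Choose $0 < \ep' < \frac12$ with $(4 + \ep') / (1 - \ep') < 4 + \ep$. Fix $z$ and put $w = W(s(z))$. On $D(z)$ the function $W \circ s$ lies between $e^{-2 \eta} w$ and $e^{2 \eta} w$, by \eqref{eq:W}. Lemma \ref{lem:Conformal} then gives
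\[
(1 - C \eta)\, g \le (w^{-1} \Phi)^* g_0 \le (1 + C \eta)\, g \qquad \textrm{on}\ D(z).
\]
Take $\eta$ so small that $C \eta \le \kappa(n, \ep')$. By Lemma \ref{lem:Curvature}, the sectional curvatures of $\Phi^* g_0$ at $z$ lie in the interval
\[
\big( -(4 + \ep')\, w^{-2},\ -(1 - \ep')\, w^{-2} \big).
\]
This proves (4). Since $w^2 \le 3$, it also shows that all sectional curvatures are at most $-\frac16$. Replacing $\Phi$ by $\Phi / \sqrt{6}$ gives (3) and preserves the other properties.
\end{proof}

\subsubsection*{The proper embedding}

Here we add up the maps $p_t$ themselves. They are bounded below on the sphere, and they play the part that the polynomials of Ryll and Wojtaszczyk \cite{RW} play in other constructions on the ball.

\begin{proof}[Proof of Theorem \ref{thm:Proper}]
Let $G_0$ be a constant unit vector in $\bbC^{q + 1}$ and let $a_0 = 0$. At step $j \ge 1$, apply Proposition \ref{prop:Add} to $G = G_{j - 1}$, $b_a = p_a$ and $\tau = 2^{-j-1}$. The family $(p_a)$ qualifies by Lemma \ref{lem:Pieces}. Choose a sufficiently large $a_j \ge a_{j - 1} + 1$, let $H_j$ be the resulting map, and put $G_j = G_{j - 1} + H_j$. By \eqref{eq:Pythagoras},
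\begin{equation}\label{eq:Growth}
|G_j|^2 \ge \frac12 + \sum_{i = 1}^j |p_{a_i}|^2,
\end{equation}
so $G_j$ has no zero and the induction continues.

By Lemma \ref{lem:Pieces} and \eqref{eq:Derivative}, at a point of depth $s$ we have
\[
\sum_{j \ge 1} \|dH_j\|_z \le \sum_{j \ge 1} \big( 30\, e^{-|s - a_j|/2} + 2^{-j-1} \big) \le C,
\]
and the series converges locally uniformly. Since also $|H_j(0)| \le 2^{-j-1}$, the maps $G_j$ converge to a holomorphic map $G$ with $\|dG\|_z \le C$ for all $z$.

For each $J$, the continuous function $\sum_{i \le J} |p_{a_i}|^2$ is at least $J / 16$ on the unit sphere. By \eqref{eq:Growth}, $|G|^2 \ge J / 16$ outside a compact subset of $\bbB^n$. Hence $G$ is proper, and
\[
\Psi(z) = \big( F(z),\ \eta z,\ \eta\, G(z) \big)
\]
is a proper holomorphic embedding. By \eqref{eq:Euclid} and \eqref{eq:F}, it satisfies
\[
(1 - C \eta)\, g \le \Psi^* g_0 \le (1 + C \eta)\, g.
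\]
Choose $\eta$ with $C \eta \le \min(\ep, \kappa(n, \ep))$ and apply Lemma \ref{lem:Curvature}.
\end{proof}

\section{Sharpness and further questions}\label{sec:Qns}

We first record that the pinching in our theorems cannot be improved. This is a direct consequence of classical results.

\begin{prop}\label{prop:Sharp}
Let $n \ge 2$.
\begin{enumerate}
\item There is no $n$-dimensional complex submanifold of $\bbC^N$, complete or not, with negative sectional curvature such that the ratio of any two sectional curvatures at the same point is at most $4$.
\item For each $N$ there is $\ep_N > 0$ such that no complete immersed $n$-dimensional complex submanifold of $\bbC^N$ has all its sectional curvatures in the interval $[-4 - \ep_N, -1 + \ep_N]$.
\end{enumerate}
\end{prop}

\begin{proof}
Berger \cite{Berger} showed that a $\frac14$-pinched K\"ahler curvature tensor has constant holomorphic sectional curvature. The statement is pointwise and does not depend on the sign of the curvature. By Schur's lemma, a submanifold as in (1) would be locally isometric, as a K\"ahler manifold, to a multiple of $g$. This contradicts Calabi's theorem \cite{Calabi}.

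Suppose that (2) fails for some $N$, and take counterexamples with $\ep \to 0$. The Gauss equation says that the holomorphic sectional curvature in a unit direction $v$ is $-2 |\mathrm{II}(v, v)|^2$, so their second fundamental forms are uniformly bounded. By completeness, after a rigid motion each of them contains the graph of a holomorphic map, with uniformly bounded derivative, over a ball of fixed radius in $\bbC^n$. A subsequence of these maps converges by Montel's theorem, and the graph of the limit contradicts (1).
\end{proof}

Our method gives no useful bound on the codimension. If $Y \subset \bbC^N$ has negative sectional curvature, then it has negative bisectional curvature, so $\mathrm{II}(u, v) \neq 0$ for all nonzero $u$ and $v$. A complex bilinear map on $\bbC^n$ with this property needs a target of dimension at least $2n - 1$, so $N \ge 3n - 1$.

\begin{qtn}
What is the least $N$ for which $\bbC^N$ contains a complete $n$-dimensional complex submanifold with sectional curvature at most $-1$? Is it bounded by a polynomial in $n$?
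\end{qtn}

The complete bounded submanifolds of \cite{Globevnik, DD} are closed subsets of a Euclidean ball. We have not arranged this for ours.

\begin{qtn}
Can the map in Theorem \ref{thm:Bounded} be chosen to be a proper embedding into $\bbB^N$?
\end{qtn}

Finally, Proposition \ref{prop:Average} depends on the density of the commensurator, so it says nothing about nonarithmetic lattices or about manifolds that are not locally symmetric.

\begin{qtn}
Suppose that a compact complex manifold of dimension at least two is immersed in a flat complex torus with negative sectional curvature. Must it be a ball quotient?
\end{qtn}

\end{document}
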